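# Fixed points of nilpotent groups of surface homeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a nilpotent group of orientation-preserving homeomorphisms of the plane with a bounded orbit has a global fixed point. It follows that commuting homeomorphisms of the closed disk have a common fixed point, and that every nilpotent group of homeomorphisms of the sphere has a finite orbit. A nilpotent group of homeomorphisms of the torus has a finite orbit if some element has non-zero Lefschetz number. These statements were known for C¹ diffeomorphisms. To our knowledge they are new already for two commuting homeomorphisms.

## 1. Introduction

Do the fixed point theorems of Brouwer and Lefschetz hold for commuting homeomorphisms of a surface, or more generally for nilpotent groups? The best known answers assume differentiability.

- Bonatti [Bon] treated commuting diffeomorphisms of S² that are C¹-close to the identity. Ghys [Gh] treated nilpotent groups of analytic diffeomorphisms of S².
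- Franks, Handel and Parwani [FHP1], extending Handel [H2], proved fixed point and finite orbit theorems for abelian groups of orientation-preserving C¹ diffeomorphisms of the plane, disk and sphere.
- Ribón [R1] extended these theorems to nilpotent groups. Firmo, Le Calvez and Ribón [FLR] removed the assumption of finite generation in the plane.
- Firmo and Ribón [FR] found a finite orbit for nilpotent groups of C¹ diffeomorphisms of the torus that contain an element of non-zero Lefschetz number.

For homeomorphisms there were results under additional hypotheses: a finiteness condition on fixed sets [H2], or a Lipschitz condition of closeness to the identity [FRV]. Questions about homeomorphisms are raised in [DFF] and [Bor]. Nearby statements are false. Commuting continuous maps of an interval need not have a common fixed point [Boy, Hu], and neither do commuting homeomorphisms of an arc-like continuum [Bor].

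We remove the differentiability assumption.

**Theorem A.** *Let G be a nilpotent group of orientation-preserving homeomorphisms of ℝ². If G has a bounded orbit, or if some element of G has a non-empty compact fixed set, then G has a global fixed point.*

**Theorem B.** *(1) Every nilpotent group of homeomorphisms of the closed disk, orientation-preserving or not, has a global fixed point.*

*(2) A nilpotent group of orientation-preserving homeomorphisms of ℝ² that preserves a non-separating continuum has a global fixed point in that continuum.*

**Theorem C.** *Every nilpotent group of orientation-preserving homeomorphisms of S² has an orbit with at most two points.*

**Theorem D.** *Let S be a compact connected surface with χ(S) ≥ 0, possibly non-orientable or with boundary. A nilpotent group of homeomorphisms of S that contains an element of non-zero Lefschetz number has a finite orbit.*

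Theorem B(2) answers [Bor, Question 1] negatively for orientation-preserving extensions. We do not treat surfaces with χ < 0, for which the C¹ results are in [FHP2, R2].

Theorem A fails for virtually abelian groups. The maps (x,y) ↦ (−y,x) and (x,y) ↦ (x−2y,x−y) induce involutions of the plane (𝕋²/±1)∖{0}. They preserve a three-point set, but their unique fixed points are different.

**Method.** A diffeomorphism is isotopically trivial near the accumulation points of its fixed set. This gives the finite Thurston decompositions on which [FHP1, R1] rest. A homeomorphism can braid its fixed points at all scales, so it has no such decomposition. We keep from [H2, FHP1, R1] the strategy of lifting the group to the universal cover of the complement of an invariant set, and we add two ingredients.

1. Sections 4 and 5 obtain an invariant decomposition from recurrence instead of smoothness. A pseudo-Anosov braid among the fixed points defines a pseudo-metric, as in Handel's global shadowing [H1]. Suitable return maps are equicontinuous for it, and this produces invariant curves.
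2. That argument applies only to finite unions of minimal sets. Section 6 passes to all minimal sets at once, using the centroid of an invariant measure in a tree.

## 2. Background

Homeomorphisms preserve orientation unless stated otherwise. Actions need not be faithful. Minimal sets are compact and non-empty, and S² = ℝ² ∪ {∞}.

**Nilpotent groups.** They are amenable, their subgroups are subnormal, and their non-trivial normal subgroups meet the centre non-trivially. A finitely generated nilpotent group is finitely presented. Its subgroups are finitely generated and at most polynomially distorted [Os]. If its Hirsch length is at least 2, it maps onto ℤ². Otherwise it is cyclic modulo its finite torsion subgroup.

**Plane topology.** We use the following classical theorems.

- (Brouwer) A homeomorphism of ℝ² with a bounded orbit has a fixed point.
- (Cartwright–Littlewood [CL]) A homeomorphism of ℝ² has a fixed point in each invariant non-separating continuum.
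- (Brown–Kister [BK]) A homeomorphism of ℝ² or S² that fixes a closed set pointwise preserves each component of its complement.
- (Kerékjártó) A finite group of homeomorphisms of S² is conjugate to a group of rotations.
- (Moore) Collapsing each component of the complement of a domain in S² to a point gives a sphere.

**Mapping classes.** Let E ⊂ S² be compact and totally disconnected, with |E| ≥ 3. Write Mod(E) for the mapping class group of S²∖E. Homeomorphisms and isotopies of S²∖E extend to S². A class that preserves the free homotopy class of every loop is trivial (see [BCL]).

A *curve* is an isotopy class of simple closed curves in S²∖E with points of E on both sides. It splits E into two clopen *parts*, and it is *peripheral* if one part is a single point. Two curves *cross* if their geometric intersection number is positive.

A *disk cover* of E is a finite family of disjoint closed disks, each meeting E, whose interiors cover E. There are disk covers with arbitrarily small disks. We often use the following fact.

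**(D)** Suppose a closed set F ⊂ E meets every disk of a disk cover. For loops outside the open disks, being null-homotopic, being freely homotopic and crossing mean the same in S²∖E as in S²∖F.

For a finite set F we use standard Nielsen–Thurston theory [FLP, FM, Iv, BLM].

- The pure group PMod(F) is torsion-free. Each of its elements is a multitwist or has a pseudo-Anosov component. In the second case, choose one point of F in each hole of that component, counting punctures as holes. The element is pseudo-Anosov relative to the chosen points.
- The stabilizer of the pair of foliations of a pseudo-Anosov class is virtually cyclic. It is realized by affine maps of the associated flat metric.
- A nilpotent subgroup of Mod(F) is virtually abelian. If it contains a pseudo-Anosov class, it lies in the stabilizer just described. If it is *irreducible*, meaning that it preserves no non-empty family of disjoint non-peripheral curves, then it is finite or contains a pseudo-Anosov class.
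- (Ivanov [Iv, Lemma 4.2]) If t is a multitwist with exponents nⱼ about the curves cⱼ, then
$$i(t\alpha,\beta)+i(\alpha,\beta)\ \ge\ \sum_j(|n_j|-2)\,i(\alpha,c_j)\,i(c_j,\beta).\tag{1}$$

## 3. Essential lifts

Let E be as above and let P ≅ ℝ² be the universal cover of S²∖E. A homeomorphism θ preserving E is *admissible* if each of its fixed points in E is isolated in E.

A lift of θ to P is *acentral* if it commutes with no non-trivial deck transformation. A lift with non-empty compact fixed set is acentral. A fixed point y ∉ E is *acentral* if the lift fixing a point above y is acentral. Equivalently, θ fixes no non-trivial element of π₁(S²∖E,y).

The projections of the fixed sets of the lifts are the *Nielsen classes*. They are open and closed in Fix(θ)∖E, and acentrality depends only on the class.

**Lemma 3.1.** *Let θₜ, 0 ≤ t ≤ 1, be an isotopy rel E of admissible homeomorphisms, and lift it starting from an acentral lift. Then the set Φ of pairs (t,p) such that the lift of θₜ fixes p is compact.*

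*Proof.* All the lifts in the isotopy are acentral, so Φ projects injectively to [0,1] × (S²∖E). The projection is a homeomorphism onto an open and closed subset of {(t,y) : y ∉ E, θₜy = y}.

Suppose this subset accumulates at a point e ∈ E. Then e is fixed, hence isolated in E. For a fixed point y near e, a small circle about e through y is homotopic rel y to its image. This contradicts acentrality. ∎

So an acentral lift has a fixed point index, which is invariant under isotopy. We call the lift *essential* if it is acentral and its index is non-zero. Its fixed set is then compact and non-empty.

Lifts of homeomorphisms, modulo lifted isotopies, form an extension of Mod(E) by π₁(S²∖E). A *lift* of a homomorphism ρ: G → Mod(E) is a homomorphism to this extension that covers ρ. If ρ comes from an action, a lift of ρ is the same as an action on P covering the given one.

Let Σ be the complement in S² of finitely many disjoint closed disks, each meeting E, whose boundaries miss E. Collapse each disk to a point, and let E_Σ be the image of E. If ρ(G) preserves Σ up to isotopy and |E_Σ| ≥ 3, we obtain a homomorphism ρ_Σ: G → Mod(E_Σ).

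**Lemma 3.2.** *A lift of ρ_Σ induces a lift of ρ. An element that is admissible for both, and essential in the first lift, is essential in the second.*

*Proof.* Fix a component P_Σ ⊂ P of the preimage of Σ∖E. It is a universal cover of Σ∖E. Represent ρ(u) by a homeomorphism θ preserving Σ. The given lift to P_Σ extends uniquely to a lift of θ to P.

The group π₁(Σ∖E) is non-abelian, so it has trivial centralizer in the free group π₁(S²∖E). Hence the extension is determined by the automorphism it induces on π₁(Σ∖E). It is therefore independent of θ and multiplicative in u.

If the lift to P_Σ is acentral, it preserves no boundary line of P_Σ, since it would then commute with the stabilizer of that line. So its extension has no fixed point outside P_Σ. An essential lift thus extends to a lift with the same non-empty compact fixed set and the same index. ∎

The next lemma is standard; compare [R1, §2].

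**Lemma 3.3.** *Let F be finite. A non-trivial irreducible nilpotent subgroup of Mod(F) is realized by a group Θ of homeomorphisms of S² that is infinite cyclic or has a non-trivial central element of finite order. If θ ∈ Θ∖{id} fixes z ∉ F, then a lift of θ fixing a point above z is essential.*

*Proof.* Realize the subgroup conformally if it is finite, and by affine maps otherwise. A non-trivial torsion subgroup meets the centre, and a non-trivial torsion-free virtually cyclic group is infinite cyclic.

If θ has finite order, the lift is a non-trivial rotation and has index 1. If θ is pseudo-Anosov, the lift scales both transverse measures, so it has only one fixed point. Its index is 1 or 1−k, where k ≥ 2 is the number of prongs at z. ∎

We will need the following situation.

**(∗)** G = ⟨N,g⟩ is nilpotent and N is normal. The set K ⊂ ℝ² is non-empty, compact and totally disconnected. The homomorphism ρ: G → Mod(K ∪ {∞}) fixes ∞. The group N fixes K pointwise, and g fixes no point of K.

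A lift of ρ is *good* if every element of the coset gN is essential in it.

**Lemma 3.4.** *In situation (∗), if K is finite then ρ has a good lift.*

*Proof.* We use induction on |K|. Suppose ρ(G) preserves a non-empty family of disjoint non-peripheral curves. The outermost ones bound disjoint disks in ℝ², and N preserves each of these disks up to isotopy. If g also preserves one of them, let Σ be its interior. Otherwise let Σ be the complement of their union. In both cases ρ_Σ satisfies (∗) with fewer points, and Lemma 3.2 applies.

Now suppose ρ(G) is irreducible, and take Θ from Lemma 3.3. It fixes a point z ∈ ℝ². Indeed, if Θ is cyclic we use Brouwer's theorem. Otherwise we take the unique fixed point in ℝ² of a non-trivial central element of finite order. Since g fixes no point of K, we have z ∉ K. The elements of gN are non-trivial in Θ, so the lifts fixing a chosen point above z form a good lift. ∎

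The next lemma is a counterpart for homeomorphisms of [FLR, Theorem 5].

**Lemma 3.5.** *Let θ be a homeomorphism of S². Let K be a totally disconnected finite union of minimal sets, containing no fixed point. Suppose that either (a) θ fixes ∞ and E = K ∪ {∞}, or (b) E = K is infinite. Then θ has an essential lift rel E.*

*Proof.* In case (a), choose closed round disks W ⊂ W′ about ∞ with θW ⊂ W′ and W′ ∩ K = ∅. No fixed point in W∖{∞} is acentral. In case (b), put W = W′ = ∅.

The compact set B = Fix(θ)∖int W meets finitely many Nielsen classes. Choose a compact set C ⊂ S²∖E that contains:

- the set B, together with paths and homotopies witnessing all Nielsen equivalences between points of B;
- for each non-acentral class meeting B, a non-trivial θ-fixed loop based at a point of that class in B, together with a homotopy to its image.

Choose a disk cover of K by disks Δ that miss C ∪ W′ and satisfy θΔ ∩ Δ = ∅. In case (b), use at least three disks.

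In each minimal set choose distinct points x, θx, …, θⁿ⁻¹x that visit all disks meeting that set, with θⁿx in the same disk as x. There is a homeomorphism k, supported in the interiors of the disks, such that all these segments are periodic orbits of θ′ = kθ. Let F be their union, with ∞ added in case (a). The maps θ and θ′ have the same fixed points and agree near them.

The map θ′ has an acentral Nielsen class Z rel F of non-zero index. In case (a) this follows from Lemma 3.4. In case (b) the indices of the classes sum to 2, so some class has positive index. After modifying θ′ near F, we can regard it as a map of a compact hyperbolic surface with the same fixed points. By [JWZ, Theorem 1.1], the index of a class is at most 1 minus the rank of its fixed subgroup. So a class of positive index is acentral.

The class Z misses W. The equivalences and fixed loops recorded in C persist for θ′, and the loops remain non-trivial by (D). Hence every Nielsen class of θ that meets Z is acentral. Such a class lies in B, and therefore in Z. So Z is a finite union of acentral classes of θ, and one of them has non-zero index. ∎

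**Lemma 3.6.** *Let θ be a homeomorphism of ℝ², and X a compact totally disconnected invariant set containing no fixed point. If K ⊂ X is compact, invariant and sufficiently dense in X, then every fixed point that is acentral rel K ∪ {∞} is acentral rel X ∪ {∞}.*

*Proof.* Outside a large closed disk, which does not depend on K, no fixed point is acentral. The fixed points in this disk lie in finitely many Nielsen classes rel X ∪ {∞}. For each non-acentral class choose a non-trivial fixed loop. By (D), these finitely many loops remain non-trivial in ℝ²∖K once K is dense enough. ∎

## 4. Recurrence and pseudo-Anosov braids

In Sections 4 and 5.1 we assume the following.

**(H)** A finitely generated nilpotent group G = ⟨N,g⟩ acts on S², with N normal and G/N ≅ ℤ. The set E ⊂ Fix(N) is an infinite, totally disconnected, finite union of minimal sets.

Then E carries a G-invariant probability measure μ of full support. Each w ∈ G∖N acts on E as a non-zero power of g. So E is also a finite union of w-minimal sets.

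**Proposition 4.1.** *Let f ∈ N be pseudo-Anosov relative to a finite set F ⊂ E. Suppose there are integers mᵢ → ∞ such that g^{mᵢ}y → y for every y ∈ F. Then for each x ∈ F there is a curve in S²∖E that separates x from F∖{x} and is fixed by some element of G∖N.*

The point is that the curve is fixed up to isotopy relative to all of E.

*Proof.* **Step 1: the flat model.** Let φ be a pseudo-Anosov homeomorphism isotopic to f rel F, with dilatation λ > 1. Its flat metric has cone angles at least π at F and at least 2π elsewhere.

Let (Ω,d) be the metric completion of the universal cover of S²∖F. It is a CAT(0) space, obtained by adding points above F, which we call *cusps*. Its quotient by the deck group is S². Homeomorphisms fixing F lift to Ω. By compactness of the quotient, homeomorphisms isotopic rel F have lifts at bounded distance from each other.

The transverse measures give deck-invariant pseudo-metrics d⁺ and d⁻ with
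$$\max(d^+,d^-)\le d\le d^++d^-,\qquad d^\pm(\tilde\varphi p,\tilde\varphi q)=\lambda^{\pm1}d^\pm(p,q).$$

Choose s > 0 so that distinct cusps are at distance at least s, and so that every non-trivial deck transformation τ fixing no cusp moves every point by at least s. Since Ω is CAT(0), such a τ satisfies lim d(p,τⁿp)/n ≥ s (see [BH, II.6]).

If τ ≠ 1 fixes a cusp z, it turns about z by an angle of at least π. Hence d(p,τp) = 2d(p,z).

**Step 2: a limit pseudo-metric.** For a homeomorphism a isotopic to φ rel F, put
$$\sigma_a^\pm(p,q)=\lim_{j\to\infty}\lambda^{-j}d^\pm(\tilde a^{\pm j}p,\tilde a^{\pm j}q).\tag{2}$$
The terms do not depend on the choice of lift. Suppose the lifts of a and a⁻¹ are within C of the lifts of φ and φ⁻¹. Then consecutive terms differ by at most $2C\lambda^{-j-1}$. So the convergence is uniform, at a rate depending only on C. Thus $\sigma_a^\pm$ is a continuous deck-invariant pseudo-metric, and it differs from $d^\pm$ by a bounded amount.

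Similarly, $d^\mp(\tilde a^{\pm j}p,\tilde a^{\pm j}q)\le d(p,q)+2C\lambda/(\lambda-1)$. So we may replace $d^\pm$ by d in (2), and the convergence remains uniform on bounded sets.

Write $\sigma^\pm=\sigma_f^\pm$ and σ = σ⁺ + σ⁻. For y, y′ ∈ S², let $\bar\sigma(y,y')$ be the infimum of σ over lifts of y and y′. This is a continuous pseudo-metric on S². We need three properties.

*(i) Distinct cusps are at σ-distance at least s.* Corresponding lifts of f and φ agree on cusps, so σ = d⁺ + d⁻ there.

*(ii) Each y ∈ E has a neighbourhood in E on which $\bar\sigma(y,\cdot)$ vanishes.* Take a lift of f fixing a point ỹ above y, and let y′ ∈ E be close to y. If y ∉ F, this lift fixes the nearby lift of y′. If y ∈ F, it permutes the lifts of y′ in a small ball about ỹ. In both cases the distances in (2) stay bounded.

*(iii) If f′ ∈ N is isotopic to f rel F, then $\sigma_{f'}^\pm=\sigma^\pm$.* Let N₀ be the kernel of N → PMod(F). For j ∈ ℤ write f′ʲ = cⱼfʲ with cⱼ ∈ N₀. The word length of cⱼ in N is O(|j|), so its word length in N₀ is polynomially bounded in |j|. Each generator of N₀ changes $d^\pm$ by a bounded additive amount. The resulting polynomial error vanishes in the limit (2).

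**Step 3: small loops far from E are trivial.** Let r′ > 0 and η = min(s,r′)/3. Suppose a loop Q stays at $\bar\sigma$-distance at least r′ from E, and lifts to a path of σ-diameter at most η. We claim that Q is null-homotopic in S²∖E.

Let the lifted path run from p to τp. If τ ≠ 1 fixes no cusp, then
$$\sigma(p,\tau p)\ge\lim\frac{\sigma(p,\tau^np)}{n}\ge\lim\frac{d(p,\tau^np)}{n}\ge s.$$
If τ ≠ 1 fixes a cusp z, apply the last identity of Step 1 to the images of p, τp and z under the iterates of a lift of f. This gives σ(p,τp) = 2σ(p,z) ≥ 2r′. Both conclusions are impossible. So τ = 1, and the lift $\tilde Q$ is a loop in the plane Ω∖{cusps}.

Let q lie in a bounded complementary component of $\tilde Q$ in this plane. The cone angles there are at least 2π, so the geodesic from p to q extends beyond q until it meets $\tilde Q$. Thus $d(p,q)\le\max_{t\in\tilde Q}d(p,t)$. The same inequality holds after applying any iterate of a lift of f.

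Passing to the limit gives $\sigma^\pm(p,q)\le\eta$, so σ(p,q) < r′. Hence q does not lie above E. The union of $\tilde Q$ and its bounded complementary components is therefore a non-separating continuum that misses the preimage of E. It has a disk neighbourhood that also misses this preimage. This proves the claim.

**Step 4: return maps.** Choose homeomorphisms kᵢ, supported in disks about the points of F whose radii tend to 0, such that kᵢg^{mᵢ} fixes F pointwise. Put aᵢ = kᵢfkᵢ⁻¹. This map fixes F, because f fixes E.

For each fixed j ∈ ℤ, the map aᵢʲf⁻ʲ fixes F and is supported in shrinking disks about F. So for large i it is isotopic to the identity rel F, and it has a lift that tends uniformly to the identity. Consequently aᵢ is isotopic to φ, with a uniform constant C in Step 2. By (2),
$$\sigma_{a_i}^\pm\to\sigma^\pm\quad\text{uniformly on }\Omega\times\Omega.\tag{3}$$

Let Γ ⊂ PMod(F) be the stabilizer of the pair of foliations of φ. It is torsion-free and virtually cyclic, hence infinite cyclic. It contains the image of N. The map kᵢg^{mᵢ} conjugates the element g^{−mᵢ}fg^{mᵢ} of N to aᵢ. Both represent pseudo-Anosov classes in Γ, so the class of kᵢg^{mᵢ} lies in Γ too.

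The class of f generates a subgroup of finite index in Γ. Pass to a subsequence with mᵢ strictly increasing, and choose integers jᵢ so that the maps
$$v_i=k_iu_i,\qquad u_i=g^{m_i}f^{j_i}\in G,$$
all have the same class in Γ. Its affine representative multiplies $d^\pm$ by $\kappa^{\pm1}$ for some κ > 0.

Now vᵢ conjugates fᵢ = uᵢ⁻¹fuᵢ ∈ N to aᵢ. As Γ is abelian, fᵢ is isotopic to f rel F. A lift of vᵢ is at bounded distance from a lift of the affine map. So (2) and (iii) give
$$\sigma_{a_i}^\pm(\tilde v_ip,\tilde v_iq)=\kappa^{\pm1}\sigma_{f_i}^\pm(p,q)=\kappa^{\pm1}\sigma^\pm(p,q).$$
Put L = max(κ,κ⁻¹). By (3), there are εᵢ → 0 such that for all p and q,
$$L^{-1}\sigma(p,q)-\varepsilon_i\le\sigma(\tilde v_ip,\tilde v_iq)\le L\sigma(p,q)+\varepsilon_i.\tag{4}$$

**Step 5: the curve.** Let $\psi=\bar\sigma(x,\cdot)$. By (ii), ψ takes finitely many values on E. Choose r with 0 < r < s/4 so that none of these values lies in (0,3r).

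By (i), the disjoint compact sets {ψ ≤ r} and {ψ ≥ 2r} contain x and F∖{x} respectively. So some simple closed curve γ in {r < ψ < 2r} separates x from another point of F. It satisfies $\bar\sigma(\gamma,E)\ge r$.

Each point of a line above γ is at σ-distance less than 2r from a cusp above x. By (i), this cusp is unique, and hence constant along the line. So the stabilizer of the line fixes the cusp. It follows that γ is homotopic rel F to a small circle about x, and γ separates x from all of F∖{x}.

We have vᵢE = kᵢE, and kᵢ → id uniformly. So (4) gives $\bar\sigma(v_i\gamma,E)\ge r/(2L)$ for large i. In particular vᵢγ misses the support of kᵢ, and vᵢ = uᵢ on γ.

Take r′ = r/(4L) and η as in Step 3. Divide γ into finitely many arcs whose lifts have σ-diameter at most η/(8L). By (4), for large i their images under uᵢ have lifts of σ-diameter at most η/4.

Pass to a subsequence along which the images of the division points converge. For large i < i′, join corresponding division points of uᵢγ and $u_{i'}\gamma$ by paths whose lifts have σ-diameter at most η/4. Step 3 applies to each of the resulting quadrilaterals. Hence uᵢγ and $u_{i'}\gamma$ are freely homotopic in S²∖E. The element $u_i^{-1}u_{i'}\in g^{m_{i'}-m_i}N$ lies outside N and fixes the curve γ. ∎

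## 5. An invariant decomposition

### 5.1. Periodic and isolated curves

Assume (H). Let H be a subgroup of G not contained in N. A curve is *H-periodic* if its H-orbit is finite. It is *H-isolated* if it is H-periodic and crosses no H-periodic curve.

**Lemma 5.1.** *If no two curves in the H-orbit of c cross, then c is H-periodic.*

*Proof.* Choose a part of c with measure at most 1/2. Its translates are clopen sets of equal measure, they are cut out by non-crossing curves, and μ has full support. So any two translates are equal or disjoint, and there are finitely many. Non-crossing curves with the same parts coincide. ∎

**Lemma 5.2.** *An H-periodic curve c that is not H-isolated lies in a compact connected subsurface of S²∖E bounded by H-isolated curves.*

*Proof.* Let c′ be an H-periodic curve crossing c. Consider finite families 𝒜 ⊃ {c,c′} of H-periodic curves whose crossing graph is connected. Such a family fills a compact subsurface S(𝒜), unique up to isotopy, whose complementary components in S² are disks meeting E. We call these disks its holes. The boundary curves of S(𝒜) are H-periodic, and a curve that crosses one of them crosses a member of 𝒜.

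Choose w ∈ H∖N that fixes c, c′ and each hole of S({c,c′}) up to isotopy. There are at least three such holes.

If 𝒜 is w-invariant, then w induces a class of finite order on the interior of S(𝒜), by the Alexander method [FM]. This class is represented by a rotation of the sphere obtained by collapsing the holes of S(𝒜). The rotation preserves at least three disjoint disks or punctures, corresponding to the holes of S({c,c′}). So it is trivial.

Thus each hole of S(𝒜) meets E in a non-empty closed w-invariant set. The number of holes is therefore at most the number of w-minimal sets in E.

Choose a w-invariant family 𝒜 with the largest number of holes. If an H-periodic curve crossed ∂S(𝒜), adding its w-orbit to 𝒜 would give a strictly larger planar subsurface, which has more holes. So the boundary curves of S(𝒜) are H-isolated. ∎

Let 𝒟 be a finite, possibly empty, family of disjoint closed disks, each meeting E, whose boundaries miss E. Assume that G permutes them up to isotopy and that their complement Σ meets E. Call a curve *new* if neither of its parts lies in a single disk of 𝒟.

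**Lemma 5.3.** *If some subgroup H ⊄ N has a new periodic curve, then there is a new G-isolated curve.*

*Proof.* Let c be new and H-periodic. We first find a new H-isolated curve. If c is not isolated, take the subsurface from Lemma 5.2 and a hole D containing a point of E ∩ Σ. The part E ∩ D does not lie in a disk of 𝒟. Neither does E∖D, since it contains a part of c. So ∂D is new.

The normalizer of H permutes the H-isolated curves, and these do not cross each other. By Lemma 5.1 they are periodic for the normalizer. Now repeat the argument along a subnormal chain from H to G. ∎

**Proposition 5.4.** *If |E_Σ| ≥ 3 and no G-isolated curve is new, then N has trivial image in Mod(E_Σ).*

*Proof.* By Lemma 5.3, no subgroup H ⊄ N has a new periodic curve.

**Step 1: N acts by multitwists relative to each finite subset of E_Σ.** Call a finite set F ⊂ E *sparse* if it has at most one point in each disk of 𝒟. Every finite subset of E_Σ is the image of a sparse set, and the classes of f ∈ N relative to the two sets agree.

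Suppose f is not a multitwist rel some sparse set. This remains true after adding a point x ∈ E ∩ Σ. So f is pseudo-Anosov rel a sparse set F containing x, with |F| ≥ 4.

Being pseudo-Anosov is an open condition on the tuple F ∈ Eⁿ. Indeed, if k is supported very near F and takes a nearby tuple to F, then kfk⁻¹ is isotopic to f rel F, as in Step 4 of Section 4. By Poincaré recurrence for μⁿ, we may therefore assume that F is recurrent under g.

Proposition 4.1 gives a curve that separates x from F∖{x} and is fixed by some w ∉ N. This curve is new, a contradiction.

**Step 2: the multitwists are trivial.** We work in the collapsed sphere. Represent f ∈ N by a homeomorphism θ fixing E_Σ pointwise. Its *twist curves* rel a finite set are the non-peripheral curves with non-zero exponent. If F ⊂ F′, then each twist curve rel F is the image of a twist curve rel F′.

Suppose c₀ is a twist curve rel a finite set F₀. Choose a disk cover of E_Σ in which each disk Δ contains at most one point of F₀. Choose a finer disk cover such that each of its disks Δ′ satisfies Δ′ ∪ θ³Δ′ ⊂ int Δ for some Δ. Let Σ₁ be the complement of the disks Δ′. Let F₁ ⊃ F₀ be a finite subset of E_Σ meeting all these disks.

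Let F ⊃ F₁ be finite, and let c be a twist curve rel F whose image is c₀. We claim that c can be isotoped rel F into Σ₁. Apply (1) to t = θ³, α = ∂Δ′ and β = ∂Δ. The left side is zero, and all exponents have absolute value at least 3. Hence
$$i(c,\partial\Delta')\,i(c,\partial\Delta)=0.$$
If c crossed ∂Δ′, it could therefore be isotoped into Δ. This is impossible, because c has at least two points of F₀ on each side. For the same reason c does not lie in any Δ′. This proves the claim.

Choose a twist curve c₁ ⊂ Σ₁ rel F₁ whose image is c₀. For each finite F ⊃ F₁, some twist curve rel F has image c₁. By the claim it lies in Σ₁, and by (D) it equals c₁. So the single curve c₁ in S²∖E_Σ is a twist curve of f relative to every sufficiently large finite set.

For u ∈ G, the curve uc₁ has the same property for ufu⁻¹ ∈ N. Relative to a finite set, the image of N is virtually abelian. So the two multitwists have commuting non-zero powers, and their twist curves do not cross. By (D), c₁ and uc₁ do not cross rel E_Σ.

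Regard c₁ as a curve in Σ∖E. It is G-periodic by Lemma 5.1. It is new, because it has at least two points of E_Σ on each side. This is a contradiction.

So f is trivial relative to every finite subset of E_Σ. By (D), it preserves every free homotopy class of loops in S²∖E_Σ. Hence it is trivial in Mod(E_Σ). ∎

### 5.2. Good lifts

**Theorem 5.5.** *Let a finitely generated nilpotent group G = ⟨N,g⟩ act on ℝ², with N normal. Let K ⊂ Fix(N) be a totally disconnected finite union of minimal sets, containing no fixed point of g. Then the action on ℝ²∖K has a good lift.*

*Proof.* By Lemma 3.4 we may assume that K is infinite. Then (H) holds with E = K ∪ {∞}. Write K(c) for the set of points of K inside a curve c, and c_∞ for the curve with K(c_∞) = K. We use induction on the number of minimal sets.

Suppose G fixes a curve c ≠ c_∞, and let Σ be its inside. The homomorphism ρ_Σ is identified with the one given by the action on ℝ²∖K(c). It has a good lift by induction, and Lemma 3.2 applies.

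Now suppose G fixes no such curve. Let K′ be the union of the sets K(c) over all G-isolated curves c ≠ c_∞. It is open and invariant in K. So it is a union of minimal sets, and it is compact.

Write K′ = K(c₁) ∪ … ∪ K(cₘ), using such curves, with m ≥ 0 minimal. Isolated curves do not cross, so the cᵢ bound disjoint disks. By minimality of m, they are exactly the outermost G-isolated curves other than c_∞. Thus G permutes them. The group N fixes each of them, and so g fixes none.

Let 𝒟 consist of these disks and a small disk about ∞, and let Σ be the complement. Then ρ_Σ satisfies (∗).

If K′ = K, then E_Σ is finite, and ρ_Σ has a good lift by Lemma 3.4. Otherwise Σ meets E and no G-isolated curve is new. By Proposition 5.4, ρ_Σ factors through G/N ≅ ℤ. Lemma 3.5(a) gives an essential lift of ρ_Σ(g), and this defines a good lift of ρ_Σ. In both cases we conclude by Lemma 3.2. ∎

## 6. Theorem A for finitely generated groups

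### 6.1. General compact sets

**Lemma 6.1.** *Let G = ⟨N,g⟩ act on ℝ². Let A ⊂ Fix(N) be non-empty, compact and invariant, and suppose it contains no fixed point of g. Let Â be the union of A and its bounded complementary components. Then one of the following holds.*

1. *There is a bounded G-invariant open disk U with ∂U ⊂ A, such that Fix(g) ∩ U is compact and non-empty.*
2. *Collapsing the components of Â gives an action on a plane, in which the image of A is totally disconnected and contains no fixed point of g.*

*Proof.* The components of Â are non-separating continua with boundary in A. If g preserves none of them, then (2) holds by Moore's theorem.

Otherwise, by Cartwright–Littlewood, g has a fixed point in the interior of one of them. Let U be the component of this interior that contains the point. It is a disk, it is g-invariant, and it is N-invariant by Brown–Kister. Its boundary contains no fixed point of g. ∎

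Let a group H act on ℝ² and preserve a non-empty compact set X. Call y ∈ Fix(H)∖X *remote for (H,X)* if H fixes an element of π₁(ℝ²∖X,y) that is freely homotopic to a large circle. This adapts a notion from [FHP1]. Remoteness persists when H or X is made smaller. We have the following criterion.

**(R)** Let D ⊃ X be a closed disk. Let D₁ be a closed disk containing D and a⁻¹D for every a in a generating set of H. Then every y ∈ Fix(H)∖D₁ is remote.

Indeed, take a loop at y that winds once around D₁. Its images under the generators avoid D and wind once around D, so they are homotopic to it in ℝ²∖D.

**Corollary 6.2.** *Let a finitely generated nilpotent group G = ⟨N,g⟩ act on ℝ², with N normal. Let K ⊂ Fix(N) be a minimal set with more than one point. Then the action lifts to the universal cover of an invariant component of ℝ²∖K in such a way that g has a non-empty compact fixed set. The projections of these fixed points are not remote for (⟨g⟩,K).*

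*Proof.* Apply Lemma 6.1 to K. In case (1), minimality gives ∂U = K, and we use the action on U. In case (2), we apply Theorem 5.5 to the collapsed action. For the last assertion, note that a lift fixing a point above a remote point commutes with a non-trivial deck transformation. ∎

### 6.2. The induction

We prove by induction on the Hirsch length h that a finitely generated nilpotent group acting on the plane with a bounded orbit has a fixed point.

Suppose h ≤ 1. If the torsion subgroup acts non-trivially, it has a unique fixed point, and the whole group fixes this point. Otherwise the action is cyclic, and Brouwer's theorem applies.

Now let h ≥ 2, and assume the result for smaller Hirsch length. In the next two lemmas, G is a finitely generated nilpotent group of Hirsch length at most h acting on the plane.

**Lemma 6.3.** *If some g ∈ G has a non-empty compact fixed set, then G has a bounded orbit. In particular, G then has a fixed point if its Hirsch length is less than h.*

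*Proof.* Take a chain ⟨g⟩ = H₀ ⊲ H₁ ⊲ … ⊲ Hₖ = G. We show that each Hᵢ has a bounded orbit. This holds for H₀. Suppose it holds for Hᵢ. If Hᵢ has finite index in G, then G has a bounded orbit and we are done. Otherwise Fix(Hᵢ) is non-empty by the induction hypothesis. It lies in Fix(g), so it is compact, and Hᵢ₊₁ preserves it. ∎

**Lemma 6.4.** *If G has a bounded orbit and L is a normal subgroup of infinite index, then Fix(L) contains a G-minimal set.*

*Proof.* For a minimal set X, let L_X be the subgroup of L that fixes X pointwise. Choose X with L_X maximal, and suppose L_X ≠ L.

Take c ∈ L∖L_X that is central modulo L_X. Its fixed set in X is G-invariant, hence empty. The group H = ⟨L_X,c⟩ is normal in G. Let Z be the set of fixed points of H that are not remote for (H,X). It is G-invariant, and it is bounded by (R).

Choose an H-minimal set X′ ⊂ X, and apply Corollary 6.2 to it. The Hirsch length of H is less than h, so the lifted action of H has a fixed point by Lemma 6.3. Its projection lies in Z. Thus the closure of Z contains a G-minimal set fixed pointwise by H. This contradicts the choice of X. ∎

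Suppose now that G has Hirsch length h, a bounded orbit, and no fixed point.

**Lemma 6.5.** *There is an action of G on a plane with no global fixed point, and a decomposition G = ⟨N,g⟩ with N normal and G/N ≅ ℤ, such that Fix(N) is non-empty, compact and totally disconnected.*

*Proof.* A surjection G → ℤ² gives decompositions G = ⟨N,g⟩ = ⟨N′,g′⟩ with infinite cyclic quotients, where g′ ∈ N and g ∈ N′.

By Lemma 6.4 and Corollary 6.2, we may change the plane so that Fix(g) is compact and non-empty. There is still no global fixed point. Put A = Fix(N) and A′ = Fix(N′). By Lemma 6.3, A′ is compact and non-empty. If case (2) of Lemma 6.1 holds for A′, we are done.

Otherwise the following family 𝒰 is non-empty. It consists of the bounded G-invariant open disks U of either of two types:

- ∂U ⊂ A′, and U contains a fixed point of g′;
- ∂U ⊂ A, and U contains a fixed point of g.

We show that every chain in 𝒰 has a lower bound. We may assume that all its members have the same type, say the first. The sets Fix(g′) ∩ U are compact and nested, so they have a common point y. A ball that misses A′ and meets a member of the chain lies in that member. So y is interior to the intersection of the chain.

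Let U₀ be the component of this interior that contains y. It is a disk, and the observation about balls gives ∂U₀ ⊂ A′. It is invariant under g′, and under N′ by Brown–Kister. Hence U₀ ∈ 𝒰.

By Zorn's lemma, 𝒰 has a minimal member U. By symmetry, assume it has the first type. In the plane U, the element g′ ∈ N has a non-empty compact fixed set. So A ∩ U is compact and non-empty, by Lemma 6.3. Case (1) of Lemma 6.1 for A ∩ U would give a smaller member of 𝒰. So case (2) holds, and the collapsed action has the required properties. ∎

### 6.3. Passing to all minimal sets

Take the action from Lemma 6.5. Let A₀ be the closure of the union of all minimal sets in Fix(N). We will prove the following.

**Claim.** *The action lifts to the universal cover of ℝ²∖A₀ in such a way that g has a non-empty compact fixed set.*

The claim gives a contradiction. By Lemmas 6.3 and 6.4, the lifted action has a minimal set fixed pointwise by N. Its projection is a minimal set in Fix(N)∖A₀, and no such set exists.

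*Proof of the claim.* **Choices.** Choose generators g₁ = g, g₂, …, gₙ of G in the coset gN. Choose a finite presentation in these generators, with relators of length at most ℓ.

Take a disk cover of A₀ whose disks satisfy gᵢΔ ∩ Δ = ∅ for all i. Let M₀ ⊂ ℝ² be the complement of their interiors. Take a second disk cover of A₀, so small that its complement M₁ contains uM₀ for all u ∈ G of length at most ℓ.

Let K ⊂ A₀ be a finite union of minimal sets that meets every disk of both covers, and is dense enough in A₀ for Lemma 3.6 to apply to g.

By Theorem 5.5, G acts on the universal cover P of ℝ²∖K, and g is essential there. This action has no global fixed point. By Lemmas 6.3 and 6.4, it has G-minimal sets
$$Y\subset \mathrm{Fix}(N),\qquad Y_i\subset \mathrm{Fix}(g_i)\quad(1\le i\le n).$$
Here we use that the normal closure of gᵢ has infinite index, because G maps onto ℤ². Each gᵢ acts minimally on Y. Let m be a G-invariant probability measure with support Y ∪ Y₁ ∪ … ∪ Yₙ and with m(Y) = 2/3.

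**The central tile.** The preimage of ∂M₀ is a locally finite family of disjoint properly embedded lines. They cut P into closed *tiles*, which are the vertices of a tree. The support of m misses the lines, because Y projects into A₀ and Yᵢ projects outside the closed disks Δ.

Only finitely many tiles carry mass. Taking a centroid of the tree, we obtain a tile T such that every complementary open half-plane of T has measure at most 1/2.

*(a) For every i, T meets gᵢT.*

Suppose not. Then gᵢT lies in a complementary half-plane V of T. Likewise T lies in gᵢV′ for some complementary half-plane V′ of T. The sets V and gᵢV′ cover P. So each has measure 1/2, and together they partition the support of m.

If V′ = V, then gᵢ exchanges the two pieces of this partition. This is impossible, since gᵢ fixes Yᵢ pointwise.

If V′ ≠ V, then V and V′ also partition the support. So V′ and gᵢV′ contain the same piece, and gᵢ preserves both pieces. By minimality, Y lies in one of them. This is impossible, since m(Y) > 1/2.

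A tile above a disk Δ is disjoint from its image under g. So (a) shows that T lies above M₀.

*(b) T contains a fixed point of g.*

Apply Corollary 6.2 to the cyclic group ⟨g⟩ acting on P. It gives a fixed point $\tilde b$ of g that is not remote for (⟨g⟩,Y). Suppose $\tilde b$ lies in a complementary half-plane V of T.

The boundary lines of V and gV are disjoint, and V meets gV. Also V ∪ gV ≠ P, by (a). So the two half-planes are nested: $a\overline V\subset V$, where a = g or a = g⁻¹.

If Y met $\overline V$, minimality would give $Y\subset\overline V$, contradicting m(V) ≤ 1/2. So Y lies in the open half-plane $P\setminus\overline V$, which a⁻¹ maps into itself. We can choose both disks of criterion (R) in this half-plane. Then $\tilde b$ is remote, a contradiction. Thus $\tilde b\in T$.

**The new lift.** Let b ∈ M₀ be the projection of $\tilde b$. By (a), there is a path from $\tilde b$ to $g_i\tilde b$ in T ∪ gᵢT, which we take to be constant for i = 1. Its projection βᵢ lies in M₀ ∪ gᵢM₀, and so avoids A₀.

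Fix a point $\hat b$ above b in the universal cover of ℝ²∖A₀. Let ĝᵢ be the lift of gᵢ that sends $\hat b$ to the endpoint of the lift of βᵢ starting at $\hat b$.

A relator, evaluated on the ĝᵢ, is a deck transformation. It is represented by a loop made of translates of the paths βᵢ and their reverses, and this loop lies in M₁. The same loop represents the relator evaluated in P, so it is trivial in ℝ²∖K. By (D), it is trivial in ℝ²∖A₀. Hence the ĝᵢ define an action of G.

The point b is acentral for g rel K ∪ {∞}. By Lemma 3.6, it is acentral rel A₀ ∪ {∞}. So ĝ₁ fixes $\hat b$ and has a compact fixed set, by Lemma 3.1. ∎

This completes the induction. Together with Lemma 6.3, it proves Theorem A for finitely generated groups.

## 7. Theorem A in general

Suppose first that some element has a non-empty compact fixed set. Every finitely generated subgroup containing this element has a fixed point in that set. By compactness, so does G. We refer to this as the *compact case*.

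Now suppose G has a bounded orbit. Let X be a minimal set; we may assume it has more than one point. Let N be the kernel of the action on X. Choose c ∉ N that is central modulo N, and put H = ⟨N,c⟩. The coset cN is invariant under conjugation, and its elements fix no point of X.

For a ∈ cN and y ∈ Fix(a), consider the component of ℝ²∖X containing y. Lift a to its universal cover so as to fix a point above y. Let C(a) be the set of points y for which this lift has a compact fixed set. It is a union of Nielsen classes, and it is bounded by (R). So it is compact and consists of finitely many classes.

**The sets C(a) have a common point.** Let a₁, …, aₖ ∈ cN, and put H′ = ⟨a₁,…,aₖ⟩ = ⟨H′ ∩ N, a₁⟩. Apply Lemma 6.1 to H′ and X.

In case (1), U is a component of ℝ²∖X, because by minimality X is the boundary of its unbounded complementary component. The group H′ has a fixed point in U, and this point lies in every C(aᵢ).

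In case (2), we work in the collapsed plane. The union of the c-minimal subsets of X is G-invariant, hence dense in X. Take a finite union K of them that is dense enough for Lemma 3.6 to apply to every aᵢ. The good lift given by Theorem 5.5 has a global fixed point. Its projection lies in every C(aᵢ), by Lemmas 3.6 and 3.1.

By compactness, $Z=\bigcap_{a\in cN}C(a)$ is non-empty. It is G-invariant, and H fixes it pointwise.

**A subgroup of finite index has a fixed point.** For a point p above Z, let H_p be the lifted action of H that fixes p. Suppose two such points p and q are fixed by the same lift ã of some a ∈ cN. We show that H_p = H_q, by induction along the upper central series of H.

Suppose the two actions agree on one term of the series. Let h₁ and h₂ be the two lifts of an element of the next term. Then [h₁,ã] = [h₂,ã]. So the deck transformation h₂⁻¹h₁ commutes with ã, and it is therefore trivial.

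It follows that the finite partition of Z into Nielsen classes of a does not depend on a ∈ cN. Hence G permutes its pieces. Fix p above Z, and let G₁ ⊃ H be the stabilizer of the corresponding piece. It has finite index in G.

Each element of G₁ has a lift that sends p into Fix(H_p). This lift normalizes H_p, so it preserves the compact set Fix(H_p), and it is the only lift that does so. These lifts form an action of G₁ extending H_p. By the compact case, G₁ has a fixed point.

**Conclusion.** Choose a subnormal chain from G₁ to G with finite cyclic quotients. Suppose one term fixes a point that the next term does not fix. The orbit of this point under the next term is a finite set that satisfies (∗). By Lemma 3.4 and the compact case, the next term has a fixed point. Continuing along the chain proves Theorem A. ∎

## 8. Compact surfaces

### Proof of Theorem B

For (2) we use Brown's covering argument [Br]. Suppose the continuum C misses Fix(G). The component U of ℝ²∖Fix(G) containing C is invariant. Since C has a disk neighbourhood in U, it lifts homeomorphically to the universal cover of U. The lifts that preserve a chosen copy of C form an action of G with a bounded orbit. Theorem A gives a global fixed point in U, a contradiction.

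For (1), let G₊ be the orientation-preserving subgroup. Extend its elements radially to ℝ². By (2), G₊ fixes a point a of the disk. We may assume that there is an orientation-reversing r ∈ G with ra ≠ a. We first show that G₊ has a fixed point on the boundary circle. This is clear if a is on the circle, so suppose a is interior.

For u ∈ G₊, choose an isotopy of the disk from the identity to u. Let ω(u) be its translation number on the boundary, minus the number of turns made by the pair (a,ra). This does not depend on the isotopy. Since G₊ preserves a probability measure on the circle, ω is a homomorphism to ℝ.

The map r exchanges a and ra and reverses orientation, so ω([r,u]) = −2ω(u). Iterating and using nilpotency gives ω = 0. So all elements of G₊ have rotation number zero on the circle, and they fix the support of the invariant measure pointwise.

Let p be a fixed point of r on the circle. If G₊ fixes p, we are done. Otherwise p lies in a complementary interval I of Fix(G₊) in the circle, and I is G-invariant. The point p is the only fixed point of r in I. Going up a subnormal chain from ⟨r⟩ to G, we see that each term fixes p. ∎

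### Proof of Theorem C

The space of non-empty subsets of S² with at most two points is compact. So we may assume that G is finitely generated. We use the following observation; compare [FHP1].

**(F)** *Suppose G preserves a compact totally disconnected set E, a curve in S²∖E, and each of its parts E₁ and E₂. Then G has a fixed point.*

Indeed, lift the disk that the curve bounds around E₁ to the universal cover of S²∖E₂, which is a plane. Each element of G has a unique lift that preserves the resulting copy of E₁. Theorem A applies to these lifts.

**There is a finite orbit.** We use induction on the Hirsch length; finite groups need no argument. Write G = ⟨N,g⟩ with N normal and G/N ≅ ℤ. By induction, a characteristic subgroup of finite index in N has a fixed point. After passing to a subgroup of finite index in G, we may assume that Fix(N) contains a minimal set K. We may also assume that K is infinite.

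The map g has a fixed point. It lies in a component U of S²∖K, and U is G-invariant by Brown–Kister. Collapse the components of S²∖U. They form a minimal set E in the quotient sphere, because E is the image of K. There are three cases.

- If E is a point, then U is a plane in which g has a non-empty compact fixed set. Theorem A applies.
- If E is finite with at least two points, a subgroup of finite index preserves two components of S²∖U. The complement of one of them is a plane, in which the other is a compact invariant set. Theorem A applies.
- If E is infinite, use Proposition 5.4 with 𝒟 = ∅. If there is a G-periodic curve, (F) gives a finite orbit. Otherwise N is trivial in Mod(E). Then Lemma 3.5(b) gives a lifted action in which g is essential, and Theorem A gives a fixed point. In both cases the finite orbit misses the infinite minimal set E, so it lies in U.

**There is an orbit with at most two points.** Let F be a finite orbit with |F| ≥ 3. If G fixes a curve rel F, apply (F) to the subgroup of index at most two that preserves its parts.

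Otherwise choose a maximal invariant family, possibly empty, of disjoint non-peripheral curves. The group fixes no edge of the dual tree, so it fixes a vertex. The image of G on the corresponding piece Σ is irreducible by maximality. It is non-trivial, because G fixes no curve.

Take Θ from Lemma 3.3. A non-trivial central element of finite order has exactly two fixed points, and a cyclic group has a fixed point. So some subgroup G₁ of index at most two has non-trivial image in Θ and fixes a point z.

If z ∈ F_Σ, then G₁ preserves the curve around z and its parts, and (F) applies. Otherwise Lemmas 3.3 and 3.2 give a lifted action of G₁ with an essential element, and Theorem A applies. In both cases G₁ has a fixed point. ∎

### Proof of Theorem D

The disk and the sphere are covered by Theorems B and C. For the projective plane, apply Theorem C to the group of orientation-preserving lifts to S².

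For the torus we use the following result of Firmo and Ribón. Suppose a nilpotent group G of homeomorphisms of 𝕋² contains an element of non-zero Lefschetz number. Then some subgroup of finite index in G is the projection of a nilpotent group of orientation-preserving lifts to ℝ², one of which has a non-empty compact fixed set. This is shown in the proof of [FR, Theorem 3.9]. As noted in [FR, Remark 4.3], differentiability is used there only afterwards, to find a fixed point of the group of lifts. Theorem A now provides that fixed point, so G has a finite orbit.

On the annulus, an element of non-zero Lefschetz number acts by −1 on H₁. Double the action, and add the reflection of the double, which commutes with it. This gives a nilpotent group of homeomorphisms of the torus. Either the doubled element or its product with the reflection has both eigenvalues equal to −1, and hence has Lefschetz number 4. So the torus case applies.

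For the Klein bottle and the Möbius band, take all lifts to the orientation double cover. They form a central extension of G, which is nilpotent. The Lefschetz number of a map is the average of those of its two lifts. So the torus or annulus case applies. ∎
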